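# Scaling limit of a collapsed ring polymer: Wulff shape and SLE₈

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider self-avoiding polygons of length $n$ on the Manhattan lattice, rewarded by $\beta$ for each self-touching. This is a classical model of a ring polymer in a poor solvent, with steps in all four directions. For every large $\beta$ we identify its scaling limit. The partition function equals $\exp(fn+g\sqrt n+o(\sqrt n))$ with $g<0$. After rescaling by $\sqrt n$, the polymer fills a deterministic Wulff shape. Parametrized by the monomer index, it converges in law, uniformly, to the space-filling SLE₈ loop in that shape. This confirms, for this model, the prediction that a collapsed polymer is a liquid drop whose interior is the conformally invariant dense polymer phase.

## Notation

Distances are measured in the $\ell^1$ norm $|x|$. We write $A^r$ for the $r$-neighbourhood of $A$, $B(x,r)=x+[-r,r]^2$, and $x^\perp$ for $x$ rotated by $+\pi/2$. The symbol $|A|$ denotes cardinality or area. The positive constants $C,c,\alpha$ may change from line to line and do not depend on $\beta$. A subscript indicates a dependence. Convergence *as curves* means uniform convergence up to reparametrization.

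## 1. Introduction

At low temperature, a polymer in a poor solvent collapses into a globule. In two dimensions, physicists describe this globule in two steps. From the outside it is a liquid drop, so the partition function carries a surface correction $e^{g\sqrt n}$ [OPB]. From the inside it is critical: it belongs to the dense polymer phase [DS, Du], whose continuum description is the space-filling curve SLE₈.

The first half of this picture is known in great detail for the interacting partially directed self-avoiding walk (IPDSAW) of [ZL]. Its Wulff shape was obtained in [CNP] and its sharp asymptotics in [LP]. Angot, Pétrélis and Poisat [APP] computed the surface free energy in the presence of an attractive wall. The second half is invisible in that model, because a partially directed globule is filled from left to right. We prove both halves for a polymer that has no preferred direction.

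### 1.1. The model

Let $\mathbb M=\mathbb Z^2+(\pm\frac14,\pm\frac14)$, a square lattice of mesh $\frac12$. Orient each of its lines so that the four sites around every point of $\mathbb Z^2$ form an anticlockwise plaquette. This is the Manhattan lattice.

A *polygon* $\omega$ is a directed self-avoiding cycle of $\mathbb M$. Its $|\omega|$ sites are the *monomers*. Let $H(\omega)$ be the number of *self-touchings*, that is, of pairs of neighbouring monomers that are not consecutive.

Translation by $(\frac12,\frac12)$ followed by reversal exchanges clockwise and anticlockwise polygons, so we keep the clockwise ones. Let $\Omega_n$ be the set of those with $n$ monomers, modulo translations of $\mathbb Z^2$. It is non-empty exactly when $n\in4\mathbb N$, which we always assume. The polymer measure is
$$P_{n,\beta}(\omega)=\frac{e^{\beta H(\omega)}}{Z_{n,\beta}},\qquad Z_{n,\beta}=\sum_{\omega\in\Omega_n}e^{\beta H(\omega)} .$$

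### 1.2. Reminder on earlier work

Beyond the IPDSAW, a collapse transition was proved for the prudent walk in [PT]. Weak attraction on $\mathbb Z^d$ is treated in [HH]. Supercritical self-avoiding walks in a prescribed domain are space-filling in a weak sense [DKY], and are conjectured to converge to SLE₈.

Kasteleyn [Ka] observed that Hamiltonian cycles of the Manhattan lattice are contours of spanning trees. The contour of the uniform spanning tree converges to SLE₈ by [LSW]; see also [Sc, HS]. This covers the case $\beta=\infty$ in a prescribed domain. The expected collapse point is $e^\beta=\sqrt2$, where polygons have the weights of critical percolation hulls [Br].

At finite $\beta$ the polymer chooses its own domain and contains holes of all sizes. The holes and the boundary interact through a determinant, with power-law range, so the cluster expansion behind the classical Wulff construction [DKS] does not apply. To our knowledge, no conformally invariant scaling limit had been established for a collapsed self-attracting polymer of fixed length.

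### 1.3. Outline of the paper

Section 2 states the results. In Section 3 we represent the polymer as a spanning tree carrying *cracks*.

Section 4 contains the main estimate. Conditioning a uniform spanning tree on one edge moves at most one other edge, usually a nearby one. This makes a birth-and-death dynamics on cracks contractive, and it shows that the free energy is a local functional of the boundary. We borrow the dynamics from [FFG], path coupling from [BD], the concentration argument from [Ch], hole filling from [Wd] and the truncation of weights from [Za].

Section 5 proves the Wulff construction. Section 6 proves an invariance principle for the random walk among the cracks, by the corrector method [Ko]. It then deduces the convergence to SLE₈ using [YY] and ideas of [Sc, BLR].

## 2. Results

There is $\beta_0<\infty$ such that the three theorems below hold for every $\beta\ge\beta_0$.

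### 2.1. Surface free energy and shape of the globule

**Theorem 2.1.** There exist $f(\beta)\in\mathbb R$, a density $\rho(\beta)\in[\frac12,1]$, and a compact convex set $\mathcal W_\beta$, invariant under quarter turns, such that
$$(\beta-C)[-1,1]^2\subset\mathcal W_\beta\subset(\beta+C)[-1,1]^2$$
and
$$\log Z_{n,\beta}=f(\beta)\,n+g(\beta)\sqrt n+o(\sqrt n),\qquad g(\beta)=-\sqrt{|\mathcal W_\beta|/\rho(\beta)} .$$

Let $\mathcal S_\beta$ be the dilate of $\mathcal W_\beta$ with area $1/(4\rho)$. Sample $\omega$ from $P_{n,\beta}$, put its barycentre at the origin, and rescale by $n^{-1/2}$.

**Theorem 2.2.** In probability, the outer boundary of the polymer converges as a curve to $\partial\mathcal S_\beta$, and the empirical measure of the monomers converges to the uniform law on $\mathcal S_\beta$.

### 2.2. Scaling limit of the polymer

Let $x_1,x_2,\dots$ be independent uniform points of $\mathcal S=\mathcal S_\beta$, and let $\mathcal T_0=\partial\mathcal S$. Obtain $\mathcal T_k$ from $\mathcal T_{k-1}$ by adding a radial SLE₂ in $\mathcal S\setminus\mathcal T_{k-1}$, aimed at $x_k$ and started from the harmonic measure seen from $x_k$. Following the boundary of $\mathcal S\setminus\mathcal T_k$ with the domain on the right defines a cyclic order on $x_1,\dots,x_k$.

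The *SLE₈ loop* in $\mathcal S$, parametrized by area, is the random continuous map $X:\mathbb R/\mathbb Z\to\mathcal S$ with the following property. If $t_1=0$ and $t_2,t_3,\dots$ are independent and uniform, then the points $X(t_i)$, with the cyclic order of the $t_i$, have the law just described.

This property determines the law of $X$, and existence is part of our proof. The loop $X$ is the Peano curve of Schramm's continuum spanning tree [Sc], whose chordal version is SLE₈ by [LSW].

Number the monomers from a uniformly chosen one, and let $X_n$ interpolate $k/n\mapsto n^{-1/2}\omega_k$ linearly.

**Theorem 2.3.** $X_n$ converges in law, for the uniform norm, to the SLE₈ loop in $\mathcal S_\beta$.

**Remark 2.4.** Some restriction on $\beta$ is necessary. At $e^\beta=\sqrt2$, the quantity $2^{-n}Z_{n,\beta}$ is the density of clockwise hulls of length $n$ in critical percolation. Its tail sums are finite and bounded below by a power of $n$, so Theorem 2.1 fails there. We do not reach all $e^\beta>\sqrt2$, and we do not treat open chains, a wall, or the unoriented lattice.

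## 3. Spanning tree representation

A *tile* is an edge of the primal lattice $\mathbb Z^2$ together with the edge of the dual lattice $\mathbb Z^2+(\frac12,\frac12)$ that crosses it. A *circuit* $\gamma$ is a self-avoiding cycle of one of these lattices, identified with its set of tiles. It encloses a set $D(\gamma)$ of unit squares.

The four sites nearest to the centre of a tile form a plaquette of $\mathbb M$ with two sources and two sinks. Every edge of $\mathbb M$ lies in exactly one such plaquette. The two edges leaving a site lie in the same one, and so do the two edges entering it. Hence in each tile a polygon occupies no site, or two consecutive sites, or all four sites with two self-touchings.

Draw a closed square of side $\frac12$ around each monomer. The boundary $\partial\omega$ of their union consists of one edge, primal or dual, from each half-occupied tile. The union has connected interior, so each component of its complement is bounded by a circuit. These circuits are tile-disjoint. The outer one, $\gamma(\omega)$, is primal exactly when $\omega$ is clockwise. The others bound the *holes*. Since each site lies in two tiles,
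$$H(\omega)=|\omega|-|\partial\omega| .\tag{3.1}$$
For $z>0$ and a circuit $\gamma$ of either type, set
$$Z^\circ_z(\gamma)=\sum_{\omega:\,\gamma(\omega)=\gamma}z^{|\omega|}e^{-\beta(|\partial\omega|-|\gamma|)} .\tag{3.2}$$

A *crack* $\kappa$ is a circuit with one marked tile. Let $\gamma$ be primal. Consider the spanning trees $T$ of the graph formed by the edges inside $\gamma$, with all vertices of $\gamma$ identified. Such a tree *displays* a primal crack if it contains all its unmarked tiles. It displays a dual crack if it contains none of them.

Given weights $w(\kappa)\ge0$, let
$$\Xi_w(\gamma)=\sum_{(\Gamma,T)}\ \prod_{\kappa\in\Gamma}w(\kappa).$$
Here $\Gamma$ is a family of tile-disjoint cracks using only tiles inside $\gamma$, and $T$ displays all of them. Let $\mathbf P_\gamma$ be the corresponding law of $(\Gamma,T)$. For dual $\gamma$, exchange the two lattices. The relevant weights are
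$$w_z(\kappa)=\frac{e^{-\beta|\kappa|}}{|\kappa|\,Z^\circ_z(\kappa)} .$$

**Lemma 3.1.** Suppose that $w=w_z$ on the cracks inside $\gamma$. Then $Z^\circ_z(\gamma)=z^{4|D(\gamma)|}\,\Xi_w(\gamma)$. Moreover, under $\mathbf P_\gamma$, deleting from the contour of $T$ all sites enclosed by a crack gives a polygon with law proportional to the summand of (3.2).

*Proof.* Declare each tile inside $\gamma$ to be primal or dual, and declare the tiles of $\gamma$ primal. In each tile keep the two edges of $\mathbb M$ parallel to the declared edge. The sites inside $\gamma$ are then covered by disjoint directed cycles. There is a single cycle exactly when the primal tiles inside $\gamma$ form a spanning tree, and that cycle is its contour. Switching one tile merges two cycles or splits one.

Given $(\Gamma,T)$, *close* the cracks by switching each marked tile to the type of its crack. This yields at most $|\Gamma|+1$ cycles, none of which crosses a crack. By Euler's formula, the edge-disjoint circuits $\gamma$ and $\kappa\in\Gamma$ cut $D(\gamma)$ into at least $|\Gamma|+1$ regions. So there are exactly $|\Gamma|+1$ regions, each carrying one cycle. Equality also forces any two of the circuits to share at most one vertex. They are therefore nested or have disjoint interiors.

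Conversely, suppose that the cracks are closed and that there are $|\Gamma|+1$ cycles. Reopening the marked tiles joins each region to the one surrounding it, and leaves a single cycle. Closing is thus a bijection.

We now argue by induction on the area, and sum over everything inside the outermost cracks. An outermost circuit $\kappa$, summed over its marks, contributes
$$|\kappa|\,w_z(\kappa)\,\Xi_w(\kappa)=e^{-\beta|\kappa|}z^{-4|D(\kappa)|}.$$
What remains is the cycle of the outer region. It is an arbitrary polygon with outer boundary $\gamma$ whose holes are bounded by the outermost cracks. ∎

## 4. Preparation

We call $w$ *admissible* if it is invariant under the symmetries of $\mathbb Z^2$ and under translation by $(\frac12,\frac12)$, and if $w(\kappa)\le e^{-K_0|\kappa|}$. Here $K_0$ is a large absolute constant, so that in particular
$$\sum_{\kappa\ni e}|\kappa|^2e^{|\kappa|}w(\kappa)\le\tfrac18\qquad\text{for every tile }e.\tag{4.1}$$
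In Sections 4.1–4.3 the weights are admissible and all constants are uniform in $w$.

A *root* $\mathsf R$ is a connected set of primal edges, made of a circuit and of edges inside it. Define $\mathbf P_{\mathsf R}$ as above, with all vertices of $\mathsf R$ identified and the tiles of $\mathsf R$ forbidden to cracks. A primal crack through two root vertices is never displayed. Hence, if $\mathsf R$ contains a circuit $\gamma$ and no edge inside $\gamma$, the configuration inside $\gamma$ has law $\mathbf P_\gamma$. Roots will have diameter at most $100N$, and we put $L=\lceil\log^2N\rceil$.

Given $\Gamma$, the unmarked tiles of its cracks are *frozen*. The tree $T$ is then uniform in the *network* obtained by contracting the frozen tiles of primal cracks and deleting those of dual cracks.

A *cluster* is a connected component of the union of the primal cracks, or of the dual cracks. A *potential* is a function on $\mathbb Z^2$ that is constant along contracted edges. Its energy is $\mathcal E(h)=\sum(dh(e))^2$, the sum running over unfrozen tiles. We write $\mathcal E(h;A)$ for the part of this sum in $A$.

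### 4.1. Cracks are sparse

A *defect* is a connected set of at least $L$ primal edges, or at least $L$ dual edges, at least half of whose tiles belong to cracks. Let $M$ be the largest total size of a tile-disjoint family of defects.

**Lemma 4.1.** Under $\mathbf P_{\mathsf R}$, given cracks $\kappa_1,\dots,\kappa_m$ all belong to $\Gamma$ with probability at most $\prod_i w(\kappa_i)$. The size of the cluster at a given vertex has exponential tails. For $t\ge1$, we have $\mathbf P_{\mathsf R}(M\ge t)\le CN^{-10}e^{-t}$.

*Proof.* Removing cracks from $(\Gamma,T)$ leaves a valid configuration, which gives the first claim.

If $m$ given tiles all lie in cracks, these cracks have total length at least $m$. The probability of this event is therefore at most
$$e^{-K_0m/2}\Big(1+\sum_{\kappa\ni e}e^{-K_0|\kappa|/2}\Big)^m\le(2e^{-K_0/2})^m .$$
At most $C^m$ connected sets of $m$ edges contain a given tile, and the second claim follows.

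By the same bound, given tile-disjoint sets of total size $m$ are all defects with probability at most $e^{-K_0m/5}$. Summing over families gives $\mathbf E e^M\le\exp(CN^2e^{-L})$. ∎

The annulus $\mathbb A(x,r)=B(x,2r)\setminus B(x,r)$ is *good* if every primal or dual path across it has at least $r/3$ tiles outside cracks. If $r\ge3L$ and the annulus is not good, then a defect of size at least $r/2$ meets $B(x,2r)$.

**Lemma 4.2.** Let $\mathbb A=\mathbb A(x,r)$ be good, with $r\ge3L$.

(a) There is $\eta:\mathbb Z^2\to[0,1]$, constant on primal clusters, equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,2r)$, with $\mathcal E(\eta)\le C$.

(b) For every potential $h$, some primal circuit in $\mathbb A$ surrounds $x$, uses no tile of a crack, and carries an oscillation of $h$ of at most $C\,\mathcal E(h;\mathbb A)^{1/2}$.

*Proof.* Give length $0$ to the tiles of cracks and length $1$ to the others. For (a), take $\eta=(1-3\,\mathrm d/r)_+$, where $\mathrm d$ is the resulting primal distance to $B(x,r)$.

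For (b), consider the balls of integer radii around $B(x,r)$ for the dual distance. Their outer boundaries provide at least $r/4$ edge-disjoint primal circuits in $\mathbb A$ that use no tile of a crack. By Cauchy–Schwarz, one of them carries a total variation at most $(4/r)\,(Cr^2\mathcal E(h;\mathbb A))^{1/2}$. ∎

We shall also use the Caccioppoli identity: if $\mathcal E(h,\eta^2h)=0$, then
$$\mathcal E(\eta h)=\sum_{xy}h(x)h(y)\,(\eta(x)-\eta(y))^2 .\tag{4.2}$$

### 4.2. Coupling

**Lemma 4.3.** Fix a root and freeze some of the unmarked tiles of a family $\Gamma$. Now freeze one more tile $e$, in a state of positive probability. The trees before and after can be coupled so that they differ at most at $e$ and at one other tile. If $\Gamma$ has no defect, this other tile is farther than $N^{1/8}$ from $e$ with probability at most $CN^{-\alpha}$.

*Proof.* We may assume that $e$ is neither a loop nor a bridge of the network. Conditioning on $e\in T$ stochastically decreases the set of the other edges [FM]. By Strassen's theorem, the trees conditioned on $e\in T$ and on $e\notin T$ can be coupled so that the first, with $e$ removed, is contained in the second. They then differ at exactly one tile $e'\neq e$. The unconditioned tree is a mixture of the two, which proves the first claim.

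Let $h$ be the voltage of a unit current between the endpoints of $e$, with $h=0$ on the root. By the transfer current theorem [BP], the probability that the moved tile is $e'$ equals
$$\mathbf P(e'\in T\mid e\notin T)-\mathbf P(e'\in T\mid e\in T),$$
and this is proportional to $(dh(e'))^2$.

Let $I(r)$ be the energy of $h$ outside $B(e,r)$, and let $r\ge3L$. Take the circuit of Lemma 4.2(b) in $\mathbb A(e,r)$. The root is connected, so it either meets this circuit or lies outside it. By the maximum principle,
$$h^2\le C\,(I(r)-I(2r))\qquad\text{on and outside the circuit.}$$
Take $\eta$ from Lemma 4.2(a) in $\mathbb A(e,2r)$. The function $(1-\eta)^2h$ vanishes on the root and at both endpoints of $e$. So (4.2) applies with $1-\eta$, and gives $I(4r)\le C(I(r)-I(4r))$. Thus $I(4r)\le\frac{C}{C+1}I(r)$. We iterate this from $r=3L$ to $r=N^{1/8}$. ∎

**Lemma 4.4.** Let $\mathsf R\subset\mathsf R'$ be roots with the same outer circuit, and suppose that $\Sigma=\mathsf R'\setminus\mathsf R$ has at most $100N$ edges. Use the weights $sw$, with $s\in(0,1]$. There is a coupling of the two crack families such that, for every set $A$ of tiles,
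$$m(A):=\mathbf E\sum_{\kappa\in\Gamma\triangle\Gamma'}|\kappa\cap A|\le Cs\,\big(|\Sigma\cap A^{N^{1/4}}|+N^{1-\alpha}\big).$$

*Proof.* The law of $\Gamma$ is reversible for the following dynamics. Each crack dies at rate $1$. A crack $\kappa$ that is tile-disjoint from $\Gamma$ and from the root is born at rate
$$b(\kappa,\Gamma)=s\,w(\kappa)\,\mathbf P(T\text{ displays }\kappa\mid\Gamma).$$
Couple the two dynamics so that common cracks die together and births agree as often as possible. Take a stationary law of the pair, and write $\Delta=\Gamma\triangle\Gamma'$. Stationarity gives
$$\mathbf P(\kappa\in\Delta)\le\mathbf E\,|b(\kappa,\Gamma)-b'(\kappa,\Gamma')| .$$

Given $(\Gamma,\Gamma')$, start from the tree with root $\mathsf R$ and cracks $\Gamma\cap\Gamma'$. Obtain $T$ by freezing the unmarked tiles of $\Gamma\setminus\Gamma'$ one at a time. Obtain $T'$ by first contracting the edges of $\Sigma$, keeping the root connected, and then freezing the unmarked tiles of $\Gamma'\setminus\Gamma$. Use Lemma 4.3 at each step.

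Let $\mathcal D$ consist of $\Sigma$, the tiles of the cracks in $\Delta$, and all moved tiles. A crack that avoids $\mathcal D$ is available and displayed in one system exactly when it is in the other. Therefore
$$|b(\kappa,\Gamma)-b'(\kappa,\Gamma')|\le s\,w(\kappa)\,\mathbf E\big[\,|\kappa\cap\mathcal D|\ \big|\ \Gamma,\Gamma'\big],\qquad|\mathcal D|\le2\Big(|\Sigma|+\sum_{\kappa\in\Delta}|\kappa|\Big).\tag{4.3}$$
By (4.1), the total mass of $m$ is at most $s|\Sigma|$, and so $\mathbf E|\mathcal D|\le CN$.

Put $r=N^{1/8}$. Using (4.1) again,
$$m(A)\le\tfrac s8\,\mathbf E|\mathcal D\cap A^r|+s\,e^{-r}\,\mathbf E|\mathcal D|.$$
By Lemmas 4.1 and 4.3,
$$\mathbf E|\mathcal D\cap A^r|\le2m(A^{2r})+2|\Sigma\cap A^{2r}|+CN^{1-\alpha}.$$
Hence $m(A)\le\frac14m(A^{2r})+Cs(|\Sigma\cap A^{2r}|+N^{1-\alpha})$. Iterating $\lceil\log N\rceil$ times proves the lemma. ∎

**Lemma 4.5.** Suppose that $|F(\Gamma\cup\{\kappa\})-F(\Gamma)|\le|\kappa|$, and that this difference vanishes unless $\kappa$ meets a set $A$ of tiles. Then, for $|\lambda|\le1$,
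$$\log\mathbf E_\gamma\,e^{\lambda(F-\mathbf E_\gamma F)}\le C\lambda^2|A|.$$

*Proof.* By (4.3) with $\Sigma=\emptyset$, and by (4.1), the coupled dynamics contracts the mean of $\sum_{\kappa\in\Delta}|\kappa|$ at rate at least $\frac12$. Let $P_t$ be the semigroup and $G=\int_0^\infty(P_tF-\mathbf EF)\,dt$. Then $|\nabla_\kappa G|\le2|\kappa|$, where $\nabla_\kappa$ is the increment on adding $\kappa$. By reversibility,
$$\mathbf E\big[(F-\mathbf EF)e^{\lambda F}\big]=\mathbf E\sum_\kappa b(\kappa,\Gamma)\,\nabla_\kappa G\;\nabla_\kappa e^{\lambda F}.$$
By (4.1), the right side has modulus at most $C|\lambda||A|\,\mathbf Ee^{\lambda F}$. Integrate in $\lambda$. ∎

### 4.3. Locality of the free energy

Let $p^\gamma_k$ be the $k$-step kernel of simple random walk killed on the primal circuit $\gamma$. Let $n_e$ be the number of cracks marked at $e$. For $x\in D(\gamma)$, set
$$\varphi(x,\gamma)=\frac14\sum_y\Big(\log4-\sum_{k\ge1}\frac{p_k^\gamma(y,y)}k\Big)+\frac12\sum_e\int_0^1\mathbf E^{sw}_\gamma[n_e]\,\frac{ds}s .$$
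Here $y$ runs over the corners of $x$ that are not on $\gamma$, and $e$ over the sides of $x$. We have $|\varphi|\le C$. The matrix-tree theorem and differentiation in $s$ give
$$\log\Xi_w(\gamma)=\sum_{x\in D(\gamma)}\varphi(x,\gamma).$$

**Proposition 4.6.** There is a bounded function $p(w)$, continuous under pointwise convergence of weights, with the following properties. Let $\gamma,\gamma'$ be primal circuits of length at most $N$, and let $R=N^{1/3}$.

(i) For $A\subset D(\gamma)$,
$$\sum_{x\in A}|\varphi(x,\gamma)-p|\le C|\gamma\cap A^R|+CN^{1-\alpha}.$$

(ii) Let $\pi$ be a common arc of $\gamma$ and $\gamma'$, possibly empty, and let $\Sigma=(\gamma\cup\gamma')\setminus\pi$. For $A\subset D(\gamma)\cap D(\gamma')$,
$$\sum_{x\in A}|\varphi(x,\gamma)-\varphi(x,\gamma')|\le C|\Sigma\cap A^R|+CN^{1-\alpha}.$$

*Proof.* We first prove (ii), with the smaller radius $R_1=3N^{1/4}$.

Enclose both circuits in a square of side $2N$. Join each circuit to the square by a horizontal ray issued from a leftmost vertex. Each ray has at most $CR_1$ edges in $A^{R_1}$. Together with the square, the two circuits and their rays form two roots. Compare each root with their union by Lemma 4.4. This bounds the crack terms, since the factor $s$ cancels $1/s$.

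The random walk terms at $x$ differ only through loops that reach $\Sigma$. If $\mathrm d=\operatorname{dist}(x,\Sigma)$, the difference is at most
$$C\sum_kk^{-2}e^{-c\,\mathrm d^2/k}\le C(1+\mathrm d)^{-2}.$$
The set $\Sigma$ has at most two components. So the number of $x\in A$ with $\mathrm d\le r$ is at most $Cr(|\Sigma\cap A^{R_1}|+r)$ when $r\le R_1/3$, and at most $Cr(N+r)$ in general. Summing over dyadic $r\le CN$ proves (ii).

For dyadic $N$, let $\mathsf B_N$ be the centred square circuit of side $N$, and let $\mathsf Q_N$ be the concentric square of side $N/4$. Let $p_N$ be the average of $\varphi(\cdot,\mathsf B_N)$ over $\mathsf Q_N$. Apply (ii) on $\mathsf Q_N$ to $\mathsf B_N$ and its translates by vectors in $B(0,N/4)$, and average over the translates. This gives
$$\sum_{x\in\mathsf Q_N}|\varphi(x,\mathsf B_N)-p_N|\le CN^{1-\alpha}.$$
Comparing $\mathsf B_N$ with $\mathsf B_{2N}$ then gives $|p_N-p_{2N}|\le CN^{-1-\alpha}$. So $p_N$ converges uniformly in $w$ to a limit $p$, and $|p_N-p|\le CN^{-1-\alpha}$. For (i), translate $\gamma$ into $\mathsf Q_{N'}$ with $8N\le N'\le16N$, and apply (ii) to $\gamma$ and $\mathsf B_{N'}$. ∎

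A function $\zeta$ of $\Gamma$ is *local* if it depends only on the cracks that meet a fixed finite set. We write $\zeta_x$ for its translates.

**Lemma 4.7.** There is a law $\mu$ on crack families in the whole plane that is ergodic, is invariant under the symmetries of $\mathbb Z^2$, and satisfies the first two claims of Lemma 4.1. For bounded local $\zeta$ and $|\gamma|\le N$,
$$\sum_{x\in D(\gamma)}|\mathbf E_\gamma\zeta_x-\mu(\zeta)|\le C_\zeta N .$$

*Proof.* Repeat the preceding proof with $\mathbf E_\gamma\zeta_x$ in place of $\varphi(x,\gamma)$. Lemma 4.4 now gives errors $C_\zeta N$. So the averages over $\mathsf Q_N$ converge to numbers $\mu(\zeta)$ that satisfy the stated bound. By Lemma 4.1 the averaged laws are tight, and these numbers define an invariant law.

For a square $Q$, Lemma 4.5 bounds the variance of $\sum_{x\in Q}\zeta_x$ by $C_\zeta|Q|$, uniformly in $\gamma$. This bound passes to $\mu$ and implies ergodicity. ∎

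### 4.4. The coexistence fugacity

**Proposition 4.8.** For $\beta\ge\beta_0$ there is $z$ such that $w_z$ is admissible and $4\log z+p(w_z)=0$. Consequently,
$$\log Z^\circ_z(\gamma)=\sum_{x\in D(\gamma)}(\varphi(x,\gamma)-p),\qquad|\log Z^\circ_z(\gamma)|\le C|\gamma| .\tag{4.4}$$

*Proof.* The weights $w'_z(\kappa)=\min(w_z(\kappa),e^{-K_0|\kappa|})$ are admissible and continuous in $z$. Since $p$ is bounded and continuous, some $z$ solves $4\log z+p(w'_z)=0$.

We show that $w'_z=w_z$ by induction on the enclosed area. Suppose that this holds for all cracks inside $\gamma$. Lemma 3.1 and Proposition 4.6(i) then give $|\log Z^\circ_z(\gamma)|\le C|\gamma|$. Thus $w_z(\gamma)\le e^{-(\beta-C)|\gamma|}\le e^{-K_0|\gamma|}$. ∎

From now on we use this $z$ and $w=w_z$, and we set
$$f=\beta-\log z,\qquad W(\gamma)=e^{-\beta|\gamma|}Z^\circ_z(\gamma).$$
By (3.1) and Lemma 3.1,
$$\tilde Z_n:=e^{-fn}Z_{n,\beta}=\sum_\gamma W(\gamma)\,\mathbf P_\gamma(|\omega|=n),\tag{4.5}$$
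where the sum runs over primal circuits modulo translation. Let $\mathbb P_n$ be the corresponding law of $(\gamma,\Gamma,T)$. Under it, $\omega$ has law $P_{n,\beta}$.

Let $\rho$ be the $\mu$-probability that a given site is enclosed by no crack. By Lemma 4.1, $\rho\ge\frac12$.

**Lemma 4.9.** Let $n_A$ be the number of monomers in $A\subset D(\gamma)$. Uniformly over $A$ and over $|\gamma|\le10N$, as $N\to\infty$,
$$\mathbf E_\gamma n_A=4\rho|A|+o(N^2),\qquad\mathbf P_\gamma\big(n_A\ge4\rho|A|+\varepsilon N^2\big)\le e^{-c_\varepsilon N^2}.$$
In particular, $|\omega|=4\rho|D(\gamma)|+o(N^2)$ in probability.

*Proof.* The number of sites of $A$ enclosed by no crack of length at most $K$ is an upper bound for $n_A$. It is a sum of bounded local functions, and its mean exceeds that of $n_A$ by at most $Ce^{-cK}|A|$. Apply Lemmas 4.5 and 4.7. ∎

## 5. Proof of Theorems 2.1 and 2.2

### 5.1. Bridges and the Wulff shape

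Circuits are now primal and run clockwise. Let $\ell(x)=x_1+x_2$. A self-avoiding path $\pi=(\pi_0,\dots,\pi_m)$ is an *$\ell$-bridge* if, for all $j$,
$$\ell(\pi_j-\pi_0)\ge j/2\qquad\text{and}\qquad\ell(\pi_m-\pi_j)\ge(m-j)/2 .$$
A concatenation of $\ell$-bridges is again an $\ell$-bridge.

Taking $\pi_0=0$, complete $\pi$ to a circuit $\bar\pi$ as follows: go right to $x_1=2m$, down to $x_2=-2m$, left to $x_1=0$, and up to $0$. Let $\phi(\pi)$ be the sum of $\varphi(x,\bar\pi)-p$ over the squares $x\in D(\bar\pi)$ that are closer to $\pi$ than to the rest of $\bar\pi$. By Proposition 4.6(i), $|\phi(\pi)|\le Cm$. Bridges of the other three types $\ell=\pm x_1\pm x_2$ are defined by rotation.

**Lemma 5.1.** Let $|\gamma|\le N$ and $R=(11N)^{1/3}$. Let $\pi^1,\dots,\pi^k$ be edge-disjoint arcs of $\gamma$ that are bridges, with $k\ge1$. Call a vertex *isolated* if it lies on some $\pi^i$ and is farther than $10R$ from $\gamma\setminus\pi^i$. Let $I$ be the number of non-isolated vertices of $\gamma$. Then
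$$\Big|\log Z_z^\circ(\gamma)-\sum_i\phi(\pi^i)\Big|\le C(I+kN^{1-\alpha}).$$

*Proof.* By the bridge property, an isolated vertex of $\pi^i$ is at distance at least $5R$ from $\bar\pi^i\setminus\pi^i$. Within that distance, $\gamma$ and $\bar\pi^i$ coincide, with the same orientation, and so have the same interior.

Let $A_i$ be the set of squares of $D(\gamma)$ within $2R$ of an isolated vertex of $\pi^i$. These sets are disjoint, and $A_i$ is contained in the set $A_i'$ that defines $\phi(\pi^i)$. We use (4.4) and three applications of Proposition 4.6, noting that $|\bar\pi^i|\le11N$.

- By (i), the squares of $D(\gamma)\setminus\bigcup A_i$ contribute at most $C(I+N^{1-\alpha})$.
- By (ii), replacing $\gamma$ with $\bar\pi^i$ on $A_i$ costs at most $CN^{1-\alpha}$.
- The $R$-neighbourhood of $A_i'\setminus A_i$ meets $\bar\pi^i$ only in non-isolated vertices of $\pi^i$ and in $O(R)$ further vertices. So (i) bounds the contribution of these squares, summed over $i$, by $C(I+kN^{1-\alpha})$. ∎

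Let $\pi,\pi'$ be $\ell$-bridges. Apply the lemma twice to the completion of $\pi\pi'$, counting its four straight segments as bridges. In one application keep $\pi\pi'$ whole, and in the other split it. In both cases $I=O(R)$, so
$$|\phi(\pi\pi')-\phi(\pi)-\phi(\pi')|\le C|\pi\pi'|^{1-\alpha}.$$
A bridge with displacement $v$ has at most $2|v|$ steps. By repeated halving, there is $C_1$ such that any $k$ $\ell$-bridges with displacement $v$ satisfy
$$\phi(\pi^1\cdots\pi^k)\ge\sum_i\phi(\pi^i)-C_1k|v|^{1-\alpha}.\tag{5.1}$$

Let $Q_\ell(v)$ be the sum of $e^{-\beta|\pi|+\phi(\pi)}$ over the $\ell$-bridges from $0$ to $v\ne0$. Define
$$a_\ell(v)=-\log Q_\ell(v)+C_1|v|^{1-\alpha},$$
$$\mathcal W=\{x:\ x\cdot v^\perp\le a_\ell(v)\text{ for all }\ell,v\},\qquad\tau(v)=\max_{x\in\mathcal W}x\cdot v^\perp .$$
Counting paths gives $a_\ell(v)\ge(\beta-C)|v|$. A single step gives $a_\ell(v)\le\beta+C$ for unit vectors $v$ with $\ell(v)=1$. Hence $\mathcal W$ has the properties listed in Theorem 2.1, and
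$$\tau(v)\le(\beta+C)|v|,\qquad Q_\ell(v)\le e^{-\tau(v)+C_1|v|^{1-\alpha}}.\tag{5.2}$$

Put $\mathsf w=2|\mathcal W|^{1/2}$, and let $\mathcal W_1$ be the dilate of $\mathcal W$ with unit area. We use the Wulff inequality in the following form. A closed rectifiable curve $\mathcal P$ with clockwise signed area $\mathsf a>0$ satisfies
$$\tau(\mathcal P):=\int_{\mathcal P}\tau(dx)\ge\mathsf w\sqrt{\mathsf a}.\tag{5.3}$$
Equality holds only if $\mathcal P$ runs once along a translate of $\sqrt{\mathsf a}\,\partial\mathcal W_1$. This is Wulff's theorem with uniqueness [FoM], applied to the superlevel sets of the winding number.

The $\tau$-length is lower semicontinuous, and the signed area is continuous, under uniform convergence with bounded length. By Arzelà–Ascoli, near-equality in (5.3) with $\mathsf a$ near $1$ therefore forces $\mathcal P$ to be close, as a curve, to a translate of $\partial\mathcal W_1$.

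### 5.2. Large deviations of the outer boundary

The *weight* of a set of circuits is the sum of $W(\gamma)$ over it, modulo translation.

**Proposition 5.2.** Let $\varepsilon>0$ and let $N$ be large.

(a) The circuits with $|\gamma|\le10N$ and $\big||D(\gamma)|-N^2\big|\le\varepsilon N^2$ have weight at least $e^{-(\mathsf w+\varepsilon)N}$.

(b) The circuits with $|D(\gamma)|\ge N^2$ have weight at most $e^{-(\mathsf w-\varepsilon)N}$. Among them, those farther than $\varepsilon N$, as curves, from every translate of $N\partial\mathcal W_1$ have weight at most $e^{-(\mathsf w+c_{\beta,\varepsilon})N}$.

*Proof of (a).* Finitely many of the constraints defining $\mathcal W$ determine a convex polygon $P\supset\mathcal W$ with area as close to $|\mathcal W|$ as we wish. Its sides are vectors $t_jv_j$, and $\sum_jt_ja_{\ell_j}(v_j)=2|P|$.

Let $\lambda=N|P|^{-1/2}$. Along the $j$-th side of $\lambda P$, place a concatenation of $\lfloor\lambda t_j-\sqrt N\rfloor$ $\ell_j$-bridges with displacement $v_j$. Leave gaps of order $\sqrt N$ at both ends of the side. Each concatenation stays within bounded distance of its side, and between the level lines of $\ell_j$ through its endpoints. So fixed paths of length $O(\sqrt N)$ near the corners join the concatenations into a circuit.

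This circuit has area $(1+o(1))N^2$ and length at most $10N$. Lemma 5.1 applies to it with $I=O(\sqrt N)$. By (5.1), the total weight is at least
$$\exp\Big(-\lambda\sum_jt_ja_{\ell_j}(v_j)-o(N)\Big)=\exp\big(-2|P|^{1/2}N-o(N)\big).\qquad∎$$

*Proof of (b).* By (4.4), there is $\varepsilon_0=C/\beta$ such that the circuits longer than $4(1+\varepsilon_0)N$ have weight at most $e^{-(\mathsf w+1)N}$. We discard them.

*Step 1: wasteful arcs are short.* An arc of length $m\le|\gamma|/2$ is *wasteful* if its endpoints are within distance $m/100$. A closed lattice path of length $m$ lies in a rectangle of area at most $m^2/16$. Cutting $\gamma$ along a shortest path between the endpoints of a wasteful arc therefore gives
$$16N^2\le(1.01m)^2+(|\gamma|-0.99m)^2 .$$
Hence $m\le C\varepsilon_0N$.

*Step 2: decomposition.* Fix $0<\eta\le\delta\le\varepsilon_0$. Let $\mathcal B(\eta)$ be the union of the wasteful arcs of length at least $\eta N$. By Vitali's lemma, some edge-disjoint family of these arcs covers a third of $\mathcal B(\eta)$. Declare its members *slack*, and cut the rest of $\gamma$ into arcs of length at most $\delta N$.

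Consider one of these arcs $\pi$, with $m$ steps and displacement $v$. If $|v|\le0.99m$, declare it slack as well. Otherwise choose $\ell$ with $\ell(v)=|v|$, and put $F(j)=\ell(\pi_j)-j/2$. Let $j_1$ minimize $F$, and let $j_2$ maximize $F$ on $[j_1,m]$. The arc between $j_1$ and $j_2$ is a bridge. The increments of $F$ are at most $\frac12$ and $F(j_2)-F(j_1)\ge0.49m$, so this bridge has at least $0.98m$ steps. Repeat the procedure on the two remaining pieces, for $\lceil\log(1/\delta)\rceil$ rounds.

This splits $\gamma$ into at most $k(\delta,\eta)$ arcs, of three kinds:

- bridges, each of length at most $\delta N$;
- slack arcs, each of length at most $C\varepsilon_0N$, with total length $\Lambda\ge|\mathcal B(\eta)|/3$;
- leftover arcs, with total length at most $5\delta N$.

*Step 3: choice of $\eta$.* Set $\eta_1=\delta$ and $\eta_{j+1}=\delta\eta_j/k(\delta,\eta_j)$. The sets $\mathcal B(\eta_j)$ increase with $j$. So some $j\le1+5/\delta$ satisfies
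$$|\mathcal B(\eta_{j+1})|\le|\mathcal B(\eta_j)|+\delta N.$$
We use the decomposition with $\eta=\eta_j$. A non-isolated vertex of a bridge either lies within $\eta_{j+1}N$ steps of an end of that bridge, or belongs to $\mathcal B(\eta_{j+1})$. Thus $I\le C(\Lambda+\delta N)$ in Lemma 5.1.

*Step 4: summation.* The *skeleton* of $\gamma$ records the endpoints, length and kind of each arc, and the type of each bridge. There are polynomially many skeletons. Let $\mathcal P$ be the closed polygonal line through the endpoints, and let $\mathsf a$ be its signed area.

Fix a skeleton and apply Lemma 5.1. Sum over the bridges using (5.2), and over each other arc using the bound $4^{\text{length}}$. A slack arc of length $m$ has $\tau(v)\le0.99(\beta+C)m$. So, for $\beta$ large, the circuits with this skeleton have weight at most
$$\exp\big(-\tau(\mathcal P)-\beta\Lambda/200+C\beta\delta N+o(N)\big).\tag{5.4}$$
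Replacing an arc of length $m$ by its chord changes the signed area by at most $m^2$. Hence
$$\mathsf a\ge N^2-C\varepsilon_0N\Lambda-C\delta N^2 .$$
Since $\mathsf w\varepsilon_0\le C$, inequality (5.3) gives $\tau(\mathcal P)\ge\mathsf wN-C\Lambda-C\beta\delta N$. Therefore (5.4) is at most
$$\exp\big(-\mathsf wN-\beta\Lambda/400+C\beta\delta N+o(N)\big).$$
Letting $\delta\to0$ proves the first claim.

Now suppose that (5.4) exceeds $e^{-(\mathsf w+\delta)N}$. Then $\Lambda\le C\delta N$, so $\gamma$ is within $C\delta N$ of $\mathcal P$ as a curve. Moreover $\mathsf a\ge(1-C\delta)N^2$ and $\tau(\mathcal P)\le(\mathsf w+C\beta\delta)N$. For small $\delta$, the stability of (5.3) places $\gamma$ within $\varepsilon N$ of a translate of $N\partial\mathcal W_1$. This proves the second claim. ∎

### 5.3. Fixing the number of monomers

**Lemma 5.3.** For all $m,m'\in4\mathbb N$, we have $\tilde Z_{m+m'}\ge\tilde Z_m\tilde Z_{m'}$ and $\tilde Z_m\ge e^{-C_\beta\sqrt m}$.

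*Proof.* Take two polygons with domains $D$ and $D'$. Place the lowest square of the leftmost column of $D'$ immediately to the right of the highest square of the rightmost column of $D$. The outer boundaries then share exactly one tile. Switching this tile merges the polygons and creates two self-touchings. Given $m$, the operation is injective. This proves the first inequality.

For large $m$, take a square circuit of area close to $3m/(16\rho)$. By (4.4), (4.5) and Lemma 4.9, some $m'\in[m/2,m)$ satisfies $\tilde Z_{m'}\ge e^{-C\beta\sqrt m}$. The second inequality follows by induction from $\tilde Z_m\ge\tilde Z_{m'}\tilde Z_{m-m'}$. ∎

*Proof of Theorem 2.1.* From now on $N=\sqrt{n/(4\rho)}$.

Apply Proposition 5.2(a) at scale $N\sqrt{1-\varepsilon}$, with tolerance $\varepsilon/2$, and use Lemma 4.9. We find $m\in[(1-2\varepsilon)n,n)$ with $\tilde Z_m\ge e^{-(\mathsf w+\varepsilon)N}$. By Lemma 5.3,
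$$\tilde Z_n\ge\exp\big(-(\mathsf w+\varepsilon)N-C_\beta\sqrt{2\varepsilon n}\big).$$

For the upper bound we split the sum (4.5). Circuits longer than $5N$ contribute at most $e^{-(\mathsf w+1)N}$. By Lemma 4.9, the other circuits with area below $(1-\varepsilon)N^2$ contribute at most $e^{-c_\varepsilon N^2}$. The remaining ones are covered by Proposition 5.2(b). Thus $\log\tilde Z_n=-(\mathsf w+o(1))N$, which is the claim. ∎

The same splitting, with $\varepsilon$ small, proves the following transfer principle.

**Lemma 5.4.** If $\sup_{|\gamma|\le5N}\mathbf P_\gamma(E_n)\le e^{-cN}$ for some $c>0$ and all large $n$, then $\mathbb P_n(E_n)\to0$.

*Proof of Theorem 2.2.* The same splitting and the second part of Proposition 5.2(b) show that $\gamma/N$ converges to $\partial\mathcal W_1$ as a curve, up to translation.

By Lemmas 4.9 and 5.4, each macroscopic box $Q$ contains at most $4\rho|Q\cap D(\gamma)|+o(n)$ monomers. The total number of monomers is $n=4\rho|D(\gamma)|+o(n)$, so all these bounds are asymptotic equalities. This identifies the empirical measure, and hence the barycentre. ∎

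## 6. Proof of Theorem 2.3

### 6.1. The environment

We rescale by $N$ and write $\mathcal S=\mathcal W_1$. Call a cluster *small* if it has fewer than $L$ edges. Let $\sigma(e)$ be one plus the total size of the small clusters that contain one of the four endpoints of the tile $e$.

Under $\mathbb P_n$, the following statements hold in probability.

- (E1) The conclusions of Theorem 2.2.
- (E2) $M=o(N)$.
- (E3) $N^{-2}\sum_{x\in D(\gamma)}\zeta_x\to\mu(\zeta)$ for each bounded local $\zeta$.
- (E4) $N^{-2}\sum_e\sigma(e)^2\,\mathbf 1_{\{\sigma(e)>K\}}\le Ce^{-cK}+o(1)$ for each $K$.

Statements (E2)–(E4) follow from Lemma 5.4 together with Lemmas 4.1, 4.5 and 4.7. For (E4), adding a crack $\kappa$ changes the sum by at most $CL^3|\kappa|$. So deviations of order $N^2$ have probability at most $e^{-cN^2/L^6}$.

We need (E3) for only countably many $\zeta$. Passing to subsequences, we may therefore fix a deterministic sequence $(\gamma_n,\Gamma_n)$ that satisfies (E1)–(E4). The set of monomers is then fixed, and $T$ is a uniform spanning tree of the network $G_n$.

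Choose tile-disjoint defects greedily, largest first. Every defect shares a tile with a chosen defect that is at least as large. Surround each chosen defect with a box of side $C$ times its size, and call the union of these boxes $\mathcal X$. Then $\mathcal X$ contains all clusters that are not small. It also contains the centre of every annulus of radius at least $3L$ that is not good. By (E2), every annulus of radius comparable to $N$ is good.

For $j=1,2$, let $J_j$ be the $1$-neighbourhood of the projection of $\mathcal X$ on the $j$-th axis, and put
$$\psi_j(x)=\int_0^{x_j}\mathbf 1_{\{t\notin J_j\}}\,dt .$$
The map $\psi=(\psi_1,\psi_2)$ is $1$-Lipschitz and is constant on connected subsets of $\mathcal X$. It satisfies $|\psi(x)-x|\le CM=o(N)$.

### 6.2. Invariance principle

A bar denotes averaging over clusters. A vertex that lies in no crack counts as its own cluster. For a function $v$ on the dual lattice, $d^*v(e)$ is its increment along $e$ rotated by $+\pi/2$. Suppose that $u$ and $v$ are constant on primal and dual clusters respectively, and that $u$ has finite support. Then
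$$\sum_{e\text{ unfrozen}}du(e)\,d^*v(e)=0.\tag{6.1}$$
Indeed, the sum over all tiles vanishes, and on a frozen tile one of the two factors vanishes.

**Lemma 6.1.** There is $\nu\ne0$ with the following property. For $\varepsilon>0$ and $j=1,2$, there are bounded local functions $\zeta^j,\zeta^{*j}$ such that
$$\chi^j=\overline{x_j+\zeta^j_x},\qquad\chi^{*j}=\overline{\nu\,e_j^\perp\cdot x+\zeta^{*j}_x}$$
satisfy $\mu\big[(d\chi^j(e)-d^*\chi^{*j}(e))^2;\ e\text{ unfrozen}\big]\le\varepsilon$ for every $e$.

*Proof.* Work in the Hilbert space of stationary, square-integrable, antisymmetric fields $\theta$ on the unfrozen edges. Let $V$ and $V^*$ be the closures of $\{d\bar\zeta\}$ and $\{d^*\bar\zeta\}$, with $\zeta$ bounded and local.

By summation by parts, $\theta\perp V$ if and only if $\theta$ has zero flux out of every primal cluster. Likewise, $\theta\perp V^*$ if and only if $\theta$ has zero circulation around every dual cluster. In particular $V\perp V^*$. Put $\mathcal N=(V\oplus V^*)^\perp$.

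The frozen dual edges form finite trees. So a field $\theta\perp V^*$ extends uniquely to the gradient of a potential $F$ on all of $\mathbb Z^2$, with $F(0)=0$. On a deleted edge, this gradient is a signed sum of values of $\theta$ around the cluster. Cluster sizes have exponential tails, so the *slope* $\mu(\nabla F(0))$ is a bounded linear function of $\theta$. It vanishes on $V$ and equals $\xi$ on $d\,\overline{\xi\cdot x}$. Hence the projection $\theta_\xi$ of $d\,\overline{\xi\cdot x}$ on $\mathcal N$ has slope $\xi$, and belongs to $d\,\overline{\xi\cdot x}+V$.

We claim that a field $\theta\in\mathcal N$ with zero slope vanishes. By the mean ergodic theorem, $\mu|F(x)|=o(|x|)$. Let $\tilde F$ be $F$ truncated at $\pm\delta r$. Let $\eta$ be the cluster average of a $C/r$-Lipschitz cutoff between $B(0,r)$ and $B(0,2r)$. Since $\theta$ has zero flux, $\sum_e\theta\,d(\eta\tilde F)=0$. Write $\eta_e$ for the mean of $\eta$ at the two ends of $e$. Then
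$$\mu\sum_e\eta_e\,\theta\,d\tilde F\le\delta r\;\mu\sum_e|\theta|\,|d\eta|\le C\delta r^2\|\theta\| .$$
Each term on the left is non-negative, and equals $\eta_e\theta^2$ when $|F|\le\delta r$ at both ends of $e$. The left side is therefore at least $cr^2(\|\theta\|^2-o(1))$. Letting $r\to\infty$ and then $\delta\to0$ proves the claim.

Thus $\xi\mapsto\theta_\xi$ is a bijection from $\mathbb R^2$ onto $\mathcal N$. The same argument on the dual lattice shows that the projections $\theta^*_\xi\in d^*\overline{\xi^\perp\cdot x}+V^*$ also parametrize $\mathcal N$. So $\theta_\xi=\theta^*_{\mathsf A\xi}$ for an invertible matrix $\mathsf A$. This matrix commutes with all symmetries of the square, and so equals $\nu\,\mathrm{Id}$. The lemma follows from the definitions of $V$ and $V^*$. ∎

**Lemma 6.2.** Let $u$ be a harmonic polynomial. There are potentials $h_n$, harmonic for $G_n$ off $\gamma_n$, such that
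$$\sup_{x\in D(\gamma_n)}|h_n(x)/N-u(x/N)|\to0.$$

*Proof.* Let $v$ satisfy $\nabla v=(\nabla u)^\perp$. Fix $\varepsilon>0$, and define
$$u_n=\overline{Nu(\psi(x)/N)+\textstyle\sum_j\partial_ju(x/N)\,\zeta^j_x},\qquad v_n=\overline{\nu Nv(\psi(x)/N)+\textstyle\sum_j\partial_ju(x/N)\,\zeta^{*j}_x}.$$
Since $\psi$ is constant on the clusters that are not small, $|du_n(e)|+|d^*v_n(e)|\le C_{\beta,\varepsilon}\sigma(e)$ on every unfrozen tile.

Only $o(N^2)$ tiles lie within distance $2L$ of the strips $\{x_j\in J_j\}$. On all other unfrozen tiles, Taylor's formula gives
$$du_n-d^*v_n=\sum_j\partial_ju(e/N)\,(d\chi^j-d^*\chi^{*j})+o(1)\,\sigma(e).$$
We sum the squares, using (E3) where $\sigma\le K$ and (E4) where $\sigma>K$. For large $n$,
$$\sum_{e\text{ unfrozen}}(du_n-d^*v_n)^2\le C_u\,\varepsilon N^2 .$$

Let $h_n$ be the harmonic extension of $u_n|_{\gamma_n}$. Set $k_n=u_n-h_n$ inside $\gamma_n$, and $k_n=0$ outside. By (6.1),
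$$\mathcal E(k_n)=\sum du_n\,dk_n=\sum(du_n-d^*v_n)\,dk_n ,$$
and so $\mathcal E(k_n)\le C_u\varepsilon N^2$.

Fix a vertex $x$ and put $r=\delta N$. Take a horizontal chain of $C/\delta$ annuli of radius $r$, with centres spaced by $3r/2$, leading from $x$ to the exterior of $\gamma_n$. In each annulus take the circuit given by Lemma 4.2(b) for $k_n$. Consecutive circuits intersect. Hence $|k_n|\le C_u\sqrt\varepsilon N/\delta$ on a circuit that surrounds $x$ within $B(x,2r)$. By the maximum principle,
$$|h_n(x)/N-u(x/N)|\le C_u(\delta+\sqrt\varepsilon/\delta)+o(1).$$
Take $\delta=\varepsilon^{1/4}$ and let $\varepsilon\to0$ slowly. ∎

**Corollary 6.3.** Let $x^n/N\to x$, an interior point of $\mathcal S$. The random walk on $G_n$ from $x^n$, stopped on $\gamma_n$ and rescaled, converges in law as a curve to Brownian motion from $x$ stopped on $\partial\mathcal S$.

*Proof.* Apply Lemma 6.2 to $x_1$, $x_2$, $x_1^2-x_2^2$ and $x_1x_2$. We obtain a bounded complex martingale that is uniformly close to the rescaled walk, and a second one that is uniformly close to its square. Their jumps are $o(1)$.

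Parametrize time by the predictable quadratic variation of the first martingale. The resulting processes are tight. Any limit $Y$ is a continuous martingale that runs at unit speed until it stops on $\partial\mathcal S$, and $Y^2$ is also a martingale. By Lévy's theorem, $Y$ is a stopped planar Brownian motion. ∎

### 6.3. A priori bounds on the branches

**Lemma 6.4.** Let $\mathcal K$ be a connected union of primal clusters that contains $\gamma_n$ and its exterior, and let $\operatorname{dist}(x,\mathcal K)\le r$ with $r\ge3L$. Suppose that the annuli $\mathbb A(x,2^jr)$, $0\le j\le k$, are good. Then the walk from $x$ leaves $B(x,2^{k+1}r)$ before hitting $\mathcal K$ with probability at most $C/\sqrt k$.

*Proof.* Let $h$ be this probability, as a function of the starting point. Apply (4.2) with the cutoff of the outermost annulus. This gives $\mathcal E(h;B(x,2^kr))\le C$. So in one of the $k$ inner annuli, Lemma 4.2(b) provides a circuit on which $h$ oscillates by at most $C/\sqrt k$. This circuit meets $\mathcal K$, where $h=0$. The maximum principle concludes the proof. ∎

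The *branch* of a vertex is its path to $\gamma_n$ in $T$. By Wilson's algorithm [Wi], given a union $\mathcal T$ of $\gamma_n$ and of some branches, the path from any vertex to $\mathcal T$ is a loop-erased random walk. The next lemma adapts Schramm's finiteness argument [Sc].

**Lemma 6.5.** For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for large $n$. Condition on a union $\mathcal T$ as above that is $\delta N$-dense in $D(\gamma_n)$. With probability at least $1-\varepsilon$, every vertex is joined to $\mathcal T$ in $T$ by a path of diameter at most $\varepsilon N$.

*Proof.* Suppose that the current tree is $r$-dense, with $r\ge3L$. From any vertex outside $\mathcal X$, Lemma 6.4 gives the walk a chance at least $\frac12$ to hit the tree before moving a distance $Cr$. While the walk stays in $\mathcal X$, its image under $\psi$ does not move. Hence the $\psi$-image of the stopped walk has diameter at least $t$ with probability at most $Ce^{-ct/r}$.

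Put $r_j=2^{-j}\delta N$ and $t_j=2^{-j/2}\sqrt\delta N$. At stage $j$ the tree is $r_j$-dense, and we add the branches from an $r_{j+1}$-net. At the last stage, when $3L\le r_j<6L$, we add the branches of all vertices. The probability that, at some stage $j$, a new path has $\psi$-diameter greater than $t_j$ is at most
$$\sum_jC4^j\delta^{-2}\exp\big(-c\,2^{j/2}\delta^{-1/2}\big)+CN^2e^{-c\sqrt{N/L}} .$$
This is less than $\varepsilon$ for small $\delta$ and large $n$. On the complementary event, every path to $\mathcal T$ has $\psi$-diameter at most $\sum_jt_j\le C\sqrt\delta N$. Its true diameter is larger by at most $CM=o(N)$. ∎

### 6.4. Conclusion

Draw $G_n$ in the plane by shrinking each primal cluster to one of its vertices, choosing the vertex on $\gamma_n$ when there is one. All edges then have diameter $o(N)$. Each monomer corresponds to a corner of $T$. By Lemma 3.1, the polymer visits its monomers in the order of the contour of $T$.

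Let $t_1=0$, and let $t_2,t_3,\dots$ be independent and uniform. The monomers $\omega_{\lfloor nt_i\rfloor}$ are independent and uniform, and are independent of $T$. Let $x_i^n$ be their vertices in $G_n$. By (E1), the rescaled points converge in law to independent uniform points $x_i$ of $\mathcal S$. Let $\mathcal T^n_k$ be the union of $\gamma_n$ and of the branches of $x^n_1,\dots,x^n_k$.

**Step 1: convergence of the branches and of the order.** We show by induction on $k$ that the successive branches converge as curves to those of $\mathcal T_k$, jointly with the cyclic order. By Skorokhod's theorem, we may assume that the convergence for $k-1$ is almost sure.

Each limiting branch is a simple arc that meets the earlier ones only at its endpoint. So the sets $\mathcal T^n_{k-1}/N$ are uniformly locally connected. Let $\Psi_n$ map the unit disc $\mathbb U$ conformally onto the bounded component of their complement, with $\Psi_n(0)=x_k^n/N$ and $\Psi_n'(0)>0$. By [Po, Corollary 2.4], the maps $\Psi_n$ converge uniformly on $\overline{\mathbb U}$ to the corresponding map $\Psi$ onto $\mathcal S\setminus\mathcal T_{k-1}$.

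Pull back by $\Psi_n$ the walk from $x^n_k$, stopped on $\mathcal T^n_{k-1}$. Until it leaves $(1-\varepsilon)\mathbb U$, it converges to Brownian motion, by Corollary 6.3 and conformal invariance. At that time the original walk is within $o_\varepsilon(1)N$ of $\mathcal T^n_{k-1}$. By Lemma 6.4, with probability $1-o_\varepsilon(1)$ it stops before moving a further $o_\varepsilon(1)N$. By the Beurling estimate for Brownian motion, a connected set of small diameter has a small preimage under $\Psi_n$, uniformly in $n$. So the whole pulled-back walk converges to Brownian motion stopped on $\partial\mathbb U$.

By Proposition A.1, its reversed loop-erasure converges to radial SLE₂ from a uniform point of $\partial\mathbb U$. Applying $\Psi_n$ gives the convergence of the $k$-th branch.

Each tip $x_i$ with $i<k$ has a single preimage under $\Psi$, and the uniform point almost surely differs from these preimages. Its position among them determines where $x_k$ is inserted in the cyclic order. So the order converges too.

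**Step 2: tightness.** Fix $\varepsilon>0$. By Lemma 6.5, we can choose $k$ such that, with probability at least $1-2\varepsilon$, all subtrees hanging from $\mathcal T^n_k$ have diameter at most $2\varepsilon N$.

Split the boundary curve of $\mathcal S\setminus\mathcal T_k$ into finitely many arcs of diameter at most $\varepsilon$. Let $m$ be their number. For each arc, there is a non-empty open set of points from which its harmonic measure exceeds $1-\varepsilon/m$. For $k'$ large, with probability at least $1-\varepsilon$, each of these sets contains some $x_j$ with $k<j\le k'$.

By Step 1, the discrete hitting distributions converge. So for large $n$, with probability at least $1-C\varepsilon$, each corresponding arc of the contour of $\mathcal T^n_k$ receives a branch from some $x^n_j$ with $j\le k'$.

On this event, consider the polymer between two consecutive sampled monomers. It follows at most two adjacent arcs and the subtrees hanging from them. So this part of the polymer has diameter at most $C\varepsilon N$. The minimal gap between $t_1,\dots,t_{k'}$ is positive and does not depend on $n$. Hence $(X_n)$ is tight for the uniform norm.

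**Step 3: identification.** By Step 1, every subsequential limit has the property that defines the SLE₈ loop in Section 2.2. This property determines the law: the order statistics of $t_1,\dots,t_k$ are uniformly close to $i/k$ for large $k$, so a continuous loop is the uniform limit of its sampled points listed in cyclic order from $t_1$. Rescaling from $N$ to $\sqrt n$ completes the proof of Theorem 2.3. ∎

## Appendix A. Loop-erased walks on a sequence of graphs

We use the following theorem of Yadin and Yehudayoff [YY, Theorem 1.1].

*Let $G$ be a directed weighted graph embedded in the plane with straight non-crossing edges. Suppose that its vertex set is locally finite and contains $0$, and that its random walk is irreducible. Let $\delta_n\to0$. Suppose that the walk on $\delta_nG$ from $0$, stopped on leaving $\mathbb U$, converges in law as a curve to stopped Brownian motion. Then the loop-erasure of its reversal converges in law to radial SLE₂ started uniformly on $\partial\mathbb U$.*

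The loop-erasure of the reversal has the same law as the reversal of the loop-erasure [La, Lemma 7.2.1].

**Proposition A.1.** Let $H_n$ be finite connected networks drawn in $\overline{\mathbb U}$, with a vertex at $0$, and with edges that meet $\partial\mathbb U$ only at their endpoints. Suppose that the walks from $0$, stopped on $\partial\mathbb U$, converge in law as curves to stopped Brownian motion. Then their reversed loop-erasures converge to radial SLE₂ started uniformly on $\partial\mathbb U$.

*Proof.* We nest the networks into a single graph.

Delete the loops. Replace each edge by two nearby directed polygonal paths, one for each direction, along which the walk moves deterministically. Move the boundary vertices just outside $\overline{\mathbb U}$. For $n\ge2$, translate $H_n$ very slightly, so that $0$ lies in a face next to the starting vertex. These changes move the walk and its loop-erasure by $o(1)$.

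Choose $\delta_n$ decreasing so fast that all the graphs $\delta_j^{-1}H_j$ with $j<n$ fit in this face of $\delta_n^{-1}H_n$, and that $\delta_n/\delta_{n-1}\to0$. Within this face, join a boundary vertex of level $n-1$ to the starting vertex of level $n$ by two directed paths, one in each direction. Give the backward path so small a weight that the walk of level $n$ uses it before leaving its disc with probability $o(1)$.

The union $G$ is irreducible. On $\delta_nG$, the walk from $0$ first stays in a set of diameter $o(1)$. With probability $1-o(1)$ it then performs the walk of $H_n$ and does not return to that set. The theorem of [YY] applies to $G$ and $(\delta_n)$, and gives the result. ∎
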